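\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ol}{\overline}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Growth of Sobolev norms from eight Fourier modes\\
in the cubic defocusing nonlinear Schr\"odinger equation}
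\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cubic defocusing Schr\"odinger equation on the two dimensional
torus. Guardia and Kaloshin proved that, for $s>1$, the $H^s$ norm of a
solution can be multiplied by a large factor $\KK$ in time $\KK^c$. Their
data occupy more and more Fourier modes, at higher and higher frequencies,
as $\KK$ grows.

We show that eight modes are enough, for every $s>1$. When $s$ exceeds an
absolute constant, the eight frequencies can be fixed once and for all:
explicit trigonometric polynomials of size $\eps$, all with the same spectrum,
produce solutions whose $H^s$ norm reaches a negative power of $\eps$ before
time $\eps^{-3}$. Thus no smallness condition on the datum, in an analytic
norm or in any other norm, keeps these Sobolev norms uniformly bounded.
\end{abstract}

\tableofcontents

\section{Introduction}

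This paper concerns the cubic defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{eq:NLS}
-i\partial_t u+\Delta u=|u|^2u,\qquad x=(x_1,x_2)\in\TT^2=\RR^2/(2\pi\ZZ)^2 .
\end{equation}
We write $u(t,x)=\sum_{n\in\ZZ^2}\hat u(t,n)e^{in\cdot x}$ and
\[
\|u(t)\|_{H^s}^2=\sum_{n\in\ZZ^2}\langle n\rangle^{2s}|\hat u(t,n)|^2,
\qquad \langle n\rangle=(1+|n|^2)^{1/2}.
\]
Smooth data give global smooth solutions \cite{Bo93}. The mass $\int|u|^2$ and
the energy $\int\frac12|\nabla u|^2+\frac14|u|^4$ are constant in time, and
together they control the $H^1$ norm. Growth of the $H^s$ norm with $s>1$
therefore measures how much energy moves to high frequencies.

Such growth is at most polynomial in time \cite{Bo96,St97,PTV}, and Bourgain
\cite{Bo00} asked whether it can be unbounded. Colliander, Keel, Staffilani,
Takaoka and Tao \cite{CKSTT} found solutions which start arbitrarily small in
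$H^s$ and become arbitrarily large. Guardia and Kaloshin \cite[Theorem 1]{GK}
obtained a polynomial time estimate: for $s>1$ and $\KK\gg1$ there is a
solution with small mass such that
\begin{equation}\label{eq:GK}
\|u(T)\|_{H^s}\ge\KK\|u(0)\|_{H^s}\quad\text{for some }0<T\le\KK^{c(s)} .
\end{equation}
Extensions to other equations and domains can be found in
\cite{Ha14,HPTV,GHP,GG}.

Bourgain's question was recently answered by Chen \cite{Ch1}, who constructs
for each $s>1$ a solution whose $H^s$ norm tends to infinity. In \cite{Ch2},
with proofs in a separate preprint, Chen announces a smooth solution whose
$H^s$ norm is $t^{s-1+o(1)}$ along a sequence of times, as well as the upper
bound $O(t^{s-1})$ for all smooth solutions. The datum can be taken small in
any finite collection of Sobolev norms. This gives the optimal exponent for
the growth in time.

These constructions pay for a large growth with a complicated datum. In
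\cite{CKSTT,GK} the initial mass is spread over about $\KK^{2/(s-1)}$ modes,
whose positions depend on $\KK$. In \cite{Ch1,Ch2} the perturbation which
produces a given growth lies at frequencies that tend to infinity with that
growth, and its amplitude is a power of the frequency. It is not small in an
analytic norm. For simple data less is known. Kuksin's results \cite{Ku97}
need a large amplitude. Carles and Faou \cite{CF} showed that a small datum
with five modes excites arbitrarily high frequencies, but their lower bounds
do not give a large growth of any Sobolev norm. This leaves the following
question.

\medskip
{\it Can small data with a fixed finite spectrum produce arbitrarily large
Sobolev norms?}
\medskip

Our main result says that they can, and in polynomial time.

\begin{theorem}\label{thm:main}
There are constants $\alpha_1,\alpha_2,\kappa>0$ and $s_0>1$ for which the
following holds. Put $\La_0=\{(4,10),(-9,3),(-2,-8),(9,-3)\}$ and
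\[
\phi_\eps(x)=\eps\alpha_1\big(1+e^{i(x_1+x_2)}\big)
+\eps\alpha_2\big(e^{ix_1}+e^{ix_2}\big)
-i\eps^{5/3}\sum_{n\in\La_0}e^{in\cdot x}.
\]
For every small enough $\eps>0$ there is a time $0<T\le\eps^{-3}$ at which
the solution of \eqref{eq:NLS} with $u(0)=\phi_\eps$ satisfies
\[
\|u(T)\|_{H^s}\ge c_s\,\eps^{-\kappa(s-s_0)}\qquad\text{for all }s>1,
\]
where $c_s>0$ depends only on $s$. The same bound holds for every smooth
solution with $\|u(0)-\phi_\eps\|_{H^1}\le\eps^{7/3}$.
\end{theorem}

The functions $\phi_\eps$ lie in one space of dimension eight, on which all
norms are equivalent. Choosing $\eps$ in terms of $\mu$ and $\KK$ gives the
following.

\begin{corollary}\label{cor:norm}
Let $s>s_0$, and let $\|\cdot\|_*$ be any norm on the trigonometric
polynomials, for instance an analytic norm. For all $0<\mu\le1\le\KK$ there is
a solution, with datum of the form $\phi_\eps$, such that
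\[
\|u(0)\|_*\le\mu,\qquad \|u(T)\|_{H^s}\ge\KK,\qquad
0<T\le C\big(\mu^{-3}+\KK^{3/(\kappa(s-s_0))}\big).
\]
The constant $C$ depends only on $s$ and on the norm.
\end{corollary}

To our knowledge it was not known, for any $s$ and even without a time
estimate, that data small in an analytic norm can become arbitrarily large in
$H^s$. If the eight frequencies are allowed to depend on $\KK$, we reach the
whole range of exponents of \eqref{eq:GK}.

\begin{theorem}\label{thm:all}
There is an absolute constant $c>0$ for which the following holds. Let $s>1$,
let $\KK$ be large enough in terms of $s$, and let $0<\mu\le1$. Then
\eqref{eq:NLS} has a solution whose datum has exactly eight nonzero Fourier
coefficients and which satisfies
\[
\|u(0)\|_{H^s}=\mu,\qquad \|u(T)\|_{H^s}\ge\KK\,\|u(0)\|_{H^s}
\quad\text{for some }0<T\le\mu^{-2}\KK^{c/(s-1)} .
\]
\end{theorem}

\begin{remark}
The proof gives a lower bound at all intermediate times, of the form
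$(1+t/t_*)^{s-1}$ times a constant; see \eqref{eq:growth}. Both theorems also
hold on $\TT^d$, $d\ge2$, for solutions depending on two variables.
\end{remark}

\begin{remark}
Since $H^s$ is an algebra, a datum of size $\eps$ needs a time of order at
least $\eps^{-2}$ to double its norm. Taking $L=6$ and $\eta=\eps^\nu$ with
$\nu$ small in \eqref{eq:growth}, one can replace $\eps^{-3}$ in Theorem
\ref{thm:main} by $\eps^{-2-\delta}$ for any $\delta>0$. Then $\eps^{5/3}$
becomes $\eps^{1+\nu}$, and $\kappa$, $s_0$ depend on $\delta$.
\end{remark}

\begin{remark}\label{rem:limits}
One would like to have Corollary \ref{cor:norm} for every $s>1$. We do not
prove this. Our constants are crude and give $s_0=50001$. Better constants
would lower this number, but the argument cannot bring it down to $1$ (see
Section \ref{sec:features}). The exponents in our time bounds are larger than
the optimal one of \cite{Ch2}; what we improve is the class of data. We also
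do not know whether a single trigonometric polynomial can have an unbounded
orbit.
\end{remark}

\section{Main ideas and structure of the proof}

\subsection{Features of the model}\label{sec:features}

Small solutions of \eqref{eq:NLS} follow the resonant system, in which four
modes interact when they are the vertices of a rectangle.

\begin{itemize}
\item ({\it A background}) Most of the mass stays on the unit square
$P=\{0,1\}^2$. If $p\in P$ and two high modes $n,n'$ satisfy
$(n-p)\perp(n'-p)$, they create the mode $n+n'-p$. This mode need not be
present in the datum.

\item ({\it Tuning}) The process is effective only if the amplitude of $p$ has
a nonzero time average. For a plane wave the self-interaction makes the average
vanish. We find a periodic exchange of mass between the two diagonals of $P$
along which it does not vanish.

\item ({\it The dyadic model}) We construct infinitely many generations
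$\La_0,\La_1,\dots$ of four modes each. Every generation creates the next one,
whose frequencies are about $\sqrt2$ times larger. After averaging and
rescaling, the amplitudes obey $y_j'=y_{j-1}^2-2y_jy_{j+1}$. In this model the
energy placed in $\La_0$ reaches frequencies of order $\sigma$ at time
$\sigma$, and all amplitudes are $O(1/\sigma)$.

\item ({\it Stability}) In the equation for the error outside $P$, the terms
which are quadratic in the background preserve the $\ell^2$ norm. The next
terms change it at a rate $O(\sup_jy_j)$. Hence errors grow only like a power
of $\sigma$.
\end{itemize}

To absorb this power, the amplitude of $\La_0$ must be a negative power of the
frequency ratio that we want to reach. This is the origin of the threshold
$s_0$. In Theorem \ref{thm:all} we compensate by placing $\La_0$ farther from
the origin.

\subsection{Outline of the proof}

Section \ref{sec:key} states a normal form (Theorem \ref{thm:NF}), a
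description of the dyadic model (Theorem \ref{thm:dyadic}) and an approximation
result (Theorem \ref{thm:approx}), and deduces Theorems \ref{thm:main} and
\ref{thm:all} from them. The generations are studied in Section
\ref{sec:Lambda}, the background in Section \ref{sec:periodic} and the dyadic
model in Section \ref{sec:dyadic}. Theorems \ref{thm:NF} and \ref{thm:approx}
are proved in Appendices \ref{app:NF} and \ref{app:approx}. Apart from global
well-posedness, the only results we quote are the Liouville--Arnold theorem
and Bourgain's $L^4$ estimate.

\subsection{Major ingredients of the proof}

The scheme consisting of a normal form, a model on generations and an
approximation theorem is that of \cite{CKSTT,GK}. Our background is an orbit of
their toy model with two generations; for similar beating solutions see
\cite{GV,GT}. The points $i^l(1+i)^j$ which underlie our generations appear in
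\cite{CF} and \cite{Ch2}. Chen \cite{Ch1,Ch2} uses tuned harmonics of a
one dimensional solution as fourth vertices of rectangles, and in \cite{Ch2}
small offsets remove unwanted resonances. The dyadic model is a version of the
one studied in \cite{KP}. Adding products of neighbouring amplitudes to a
quadratic Lyapunov function is an idea from \cite{Che}, and decay like
$1/\sigma$ for a related dyadic model is proved in \cite{BFM}.

The new points are the choice of the background, a choice of offsets for which
the same four background modes serve all generations, and the stability
estimate. With these, the cascade runs without any preparation of the later
generations.

\section{The three key theorems}\label{sec:key}

For sequences on $\ZZ^2$ we write
$\|a\|_\alpha^2=\sum\langle n\rangle^{2\alpha}|a_n|^2$, $\|a\|=\|a\|_0$ and
$\langle a,a'\rangle=\sum a_n\ol{a'_n}$. The notation $X\lesssim Y$ means
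$X\le CY$ with an absolute constant $C$. A \emph{rectangle} always has four
distinct vertices in $\ZZ^2$.

Let $u$ be a smooth solution of \eqref{eq:NLS} and let $0<\eps\le1$. Define
$a(\tau)$, where $\tau=\eps^2t$, by
\begin{equation}\label{def:a}
\hat u(t,n)=\eps\,a_n(\eps^2t)\,e^{i(|n|^2+2\eps^2M)t},
\qquad M=\eps^{-2}\sum_n|\hat u(0,n)|^2 .
\end{equation}
If $n_1-n_2+n_3=n$, put
\[
\Omega=|n_1|^2-|n_2|^2+|n_3|^2-|n|^2=-2(n_1-n_2)\cdot(n_3-n_2).
\]
The terms of the nonlinearity with $n_1=n$ or $n_3=n$ add up to
$2Ma_n-|a_n|^2a_n$. Therefore, with a dot for $d/d\tau$,
\begin{equation}\label{eq:a}
-i\dot a=R(a)+\NN(a,\tau),
\end{equation}
where
\[
R_n(a)=-|a_n|^2a_n+\sum_{(n_1,n_2,n_3)\in\AAA(n)}a_{n_1}\ol{a_{n_2}}a_{n_3},
\qquad
\NN_n(a,\tau)=\sum_{\substack{n_1-n_2+n_3=n\\ \Omega\ne0}}
e^{i\Omega\tau/\eps^2}a_{n_1}\ol{a_{n_2}}a_{n_3}.
\]
Here $\AAA(n)$ is the set of triples such that $n_1,n_2,n_3,n$ are the
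consecutive vertices of a rectangle. The first key theorem removes $\NN$.

\begin{theorem}\label{thm:NF}
Suppose that $\|a(0)\|_1\le A$. Then $\|a(\tau)\|_1\le C_A$ for all $\tau$, and
there are sequences $\tilde a(\tau)$ and $f(\tau)$ such that
\[
-i\dot{\tilde a}=R(\tilde a)+f,\qquad
\|\tilde a(\tau)-a(\tau)\|_{2/3}+\|f(\tau)\|\le C_A\eps^2 .
\]
The constant $C_A$ depends only on $A$.
\end{theorem}

We now define the modes. Identify $\ZZ^2$ with $\ZZ[i]$. The map
\[
m\longmapsto[m]=\tfrac12(1+i)(m+1)
\]
is a similarity of the plane which sends $1+(1+i)\ZZ[i]$ onto $\ZZ[i]$. We call
$m$ the \emph{label} of $[m]$. The unit square is
\[
P=\{[1],[i],[-1],[-i]\}=\{1+i,\ i,\ 0,\ 1\}.
\]
Fix an even integer $L\ge6$ and put $z=L(2+i)$. For $\xi$ in the set
$\GG=\{i^l(1+i)^j:0\le l\le3,\ j\ge0\}$ define
\[
\om_\xi=\xi/\ol\xi\in\{\pm1,\pm i\},\qquad
n_\xi=[\xi z+\om_\xi],\qquad p_\xi=[-i\om_\xi]\in P .
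\]
The \emph{generations} are $\La_j=\{n_\xi:|\xi|^2=2^j\}$, and
$\La=\bigcup_{j\ge0}\La_j$. Since $|z|\ge6\sqrt5$, the points $n_\xi$ are
distinct, and
\begin{equation}\label{eq:size}
L\,2^{j/2}\le|n|\le2L\,2^{j/2}\qquad\text{for }n\in\La_j .
\end{equation}
For $L=6$ the set $\La_0$ is the one in Theorem \ref{thm:main}. We call
$(n_\xi,p_\xi,n_{i\xi},n_{(1+i)\xi})$ the \emph{family} of $\xi$.

\begin{proposition}\label{prop:Lambda}
Each family lists the consecutive vertices of a rectangle. Moreover, the
following properties hold.
\begin{description}
\item[$1_\La$ {\it Isolation.}] A rectangle other than $P$ has at most two
vertices in $P$. If it has two, they are adjacent, and its other vertices are
not in $\La$.
\item[$2_\La$ {\it Closure.}] A rectangle with a vertex in $P$ and at least two
vertices in $\La$ is a family.
\item[$3_\La$ {\it Few diagonals.}] Given $p\in P$ and $n\notin P$, there are at
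most four points $n'\in\La$ such that $p,n,n'$ are consecutive vertices of a
rectangle.
\end{description}
\end{proposition}

By $1_\La$, the resonant system $-i\dot\beta=R(\beta)$ preserves the space
$\CC^P$ of sequences supported on $P$. Our background is the following orbit.

\begin{proposition}\label{prop:B}
The resonant system has a periodic solution $B(\tau)\in\CC^P$ of the form
$B_{[\pm1]}=b_1$, $B_{[\pm i]}=b_2$ with these properties.
\begin{enumerate}
\item[(i)] $b_1(0),b_2(0)>0$. For all $\tau$, $|b_1|^2+|b_2|^2=1$ and
$b_1b_2\ne0$.
\item[(ii)] $b_1$ and $b_2$ have the same time average $g$, and
$g\in[\frac12,1]$.
\item[(iii)] There is $d_0>0$ such that, if $\beta(\tau)\in\CC^P$ solves
$-i\dot\beta=R(\beta)+F$ on $[0,\tau_1]$ and
\[
d:=\|\beta(0)-B(0)\|+\int_0^{\tau_1}\|F\|\,d\tau\le d_0,
\]
then $\|\beta(\tau)-B(\tau)\|\lesssim(1+\tau)d$ on $[0,\tau_1]$.
\end{enumerate}
\end{proposition}

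Let $W$ be supported on $\La$ and equal to $W_j$ on $\La_j$, with $W_{-1}=0$.
Denote by $Q(B;W)$ the part of $R(B+W)$, restricted to the complement of $P$,
which is of degree one in $B$ and two in $W$. By $2_\La$ it is supported on
$\La$. A point of $\La_j$ is adjacent to the vertex in $P$ in two families,
and, if $j\ge1$, opposite to it in one. Hence on $\La_j$
\begin{equation}\label{eq:QW}
Q(B;W)=2\,\ol{B^{(j-1)}}\,W_{j-1}^2+4\,B^{(j)}\,\ol{W_j}\,W_{j+1},
\end{equation}
where $B^{(j)}=b_2$ for even $j$ and $B^{(j)}=b_1$ for odd $j$. We replace $B$
by its average $g\one_P$. For $\eta>0$ the sequence
\begin{equation}\label{def:W}
W_j(\tau)=-i\eta\,y_j(2g\eta\tau)
\end{equation}
solves $-i\dot W=Q(g\one_P;W)$ provided that the real functions $y_j(\sigma)$
solve the \emph{dyadic model}
\begin{equation}\label{eq:dyadic}
y_j'=y_{j-1}^2-2y_jy_{j+1},\qquad j\ge0,\quad y_{-1}=0 .
\end{equation}

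\begin{theorem}\label{thm:dyadic}
System \eqref{eq:dyadic} has a solution on $[0,\infty)$ with $y_0(0)=1$ and
$y_j(0)=0$ for $j\ge1$, such that
\[
\sum_j2^jy_j(\sigma)^2=1,\qquad 0\le y_j(\sigma)\le\frac{150}{1+\sigma}
\quad\text{for all }j .
\]
Moreover, for every $\sigma\ge0$ there is $j$ with $2^{j/2}\gtrsim1+\sigma$ and
$y_j(\sigma)\gtrsim(1+\sigma)^{-1}$.
\end{theorem}

From now on $W$ is given by \eqref{def:W} with this solution, and
$\theta=1/20000$.

\begin{theorem}\label{thm:approx}
There is an absolute constant $\eta_0>0$ with the following property. Let
$L\ge6$ be even and suppose that
\begin{equation}\label{eq:hyp}
0<\eta\le\eta_0,\qquad\eta L\le1,\qquad0<\eps\le\eta^{3/2},\qquad
\|a(0)-B(0)-W(0)\|_1\le\eta^2 .
\end{equation}
Then
\[
\Big(\sum_{n\notin P}|a_n(\tau)-W_n(\tau)|^2\Big)^{1/2}\le2\eta^{7/4}
\qquad\text{for }0\le\tau\le\eta^{-1-\theta}.
\]
\end{theorem}

We combine these results. Assume \eqref{eq:hyp} and let
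$0\le\tau\le\eta^{-1-\theta}$. The time $\sigma=2g\eta\tau$ lies between
$\eta\tau$ and $2\eta\tau$. By Theorem \ref{thm:dyadic} and \eqref{eq:size}
there is $n\in\La$ with
\[
|n|\gtrsim L(1+\eta\tau),\qquad
|W_n(\tau)|\gtrsim\frac{\eta}{1+\eta\tau}\ge\tfrac12\eta^{1+\theta}.
\]
After decreasing $\eta_0$, Theorem \ref{thm:approx} gives
$|a_n(\tau)|\ge\frac12|W_n(\tau)|$. By \eqref{def:a}, for every $s>1$,
\begin{equation}\label{eq:growth}
\sup_n|n|^s|\hat u(t,n)|\ge c_s\,\eps\eta L^s\,(1+\eps^2\eta t)^{s-1}
\qquad\text{for }0\le t\le\eps^{-2}\eta^{-1-\theta}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\alpha_k=b_k(0)$, $L=6$ and $\eta=\eps^{2/3}$. The Fourier coefficients
of $\phi_\eps$ are $\eps(B(0)+W(0))$, and $\eps\eta^2=\eps^{7/3}$. So
\eqref{eq:hyp} holds for small $\eps$. Put
\[
T=\eps^{-2}\eta^{-1-\theta}=\eps^{-(8+2\theta)/3}\le\eps^{-3}.
\]
By \eqref{eq:growth}, $\|u(T)\|_{H^s}\ge c_s\eps^{5/3-2\theta(s-1)/3}$. This is
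the stated bound with $\kappa=2\theta/3$ and $s_0=1+5/(2\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $L$ be a large even integer, and put $\eta=L^{-s}$ and
$\la=\lceil\eta^{-3/(2s+2)}\rceil$. Let $u$ be the solution with
$a(0)=B(0)+W(0)$. Then $u^\la(t,x)=\la u(\la^2t,\la x)$ also solves
\eqref{eq:NLS}, and its datum has exactly eight modes. We have
\[
\|u^\la(0)\|_{H^s}=\eps\la^{1+s}D,\qquad
D^2=\sum_n(\la^{-2}+|n|^2)^s|a_n(0)|^2 .
\]
Here $1\le D\le C_s$, by Proposition \ref{prop:B}(i), \eqref{eq:size} and
$\eta L^s=1$. Choose $\eps=\mu/(\la^{1+s}D)$. Then $\|u^\la(0)\|_{H^s}=\mu$ and
$\eps\le\eta^{3/2}$, so \eqref{eq:hyp} holds. At the time
\[
T=\la^{-2}\eps^{-2}\eta^{-1-\theta}=\mu^{-2}D^2\la^{2s}\eta^{-1-\theta}
\le C_s'\,\mu^{-2}\eta^{-4-\theta},
\]
inequality \eqref{eq:growth} gives
$\|u^\la(T)\|_{H^s}\ge c_s'\,\mu\,\eta^{-\theta(s-1)}$. Let $L$ be the smallest
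even integer for which $c_s'\eta^{-\theta(s-1)}\ge\KK$. Then
$\eta^{-1}\le C_s''\KK^{1/(\theta(s-1))}$, and for large $\KK$ we obtain
$T\le\mu^{-2}\KK^{c/(s-1)}$ with $c=5/\theta$.
\end{proof}

\section{The generations: proof of Proposition \ref{prop:Lambda}}
\label{sec:Lambda}

Similarities preserve rectangles, so we work with labels. Thus
$P=\{\pm1,\pm i\}$ and the points of $\La$ are $m_\xi=\xi z+\om_\xi$. A dot
between complex numbers denotes the Euclidean scalar product.

Let $p=-i\om_\xi$. Since $\om_{i\xi}=-\om_\xi$ and $\om_{(1+i)\xi}=i\om_\xi$,
\[
m_{i\xi}-p=i(m_\xi-p),\qquad m_\xi+m_{i\xi}-p=m_{(1+i)\xi}.
\]
So each family is a square.

Call a nonzero vector \emph{special} if its argument is a multiple of
$45^\circ$. The elements of $\GG$ are special, and so are the nonzero Gaussian
integers of modulus at most $2$. A nonzero vector perpendicular to a special
one is special. We use two numerical facts.
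\begin{itemize}
\item[(a)] The vector $\xi z$ makes an angle larger than $18^\circ$ with every
special vector, because $\arg z=\arctan\frac12$.
\item[(b)] If $|w|\ge|z|$ and $|e|\le2$, the angle between $w$ and $w+e$ is at
most $\arcsin\frac{2}{6\sqrt5}<9^\circ$.
\end{itemize}

\subsection{Isolation}

In the original coordinates, a circle having a side of the unit square as a
diameter contains only two lattice points. The circumscribed circle contains
only the four vertices. Hence a rectangle with two opposite vertices in $P$ is
$P$. This covers every rectangle with three vertices in $P$.

Suppose now that $p,p'\in P$ are adjacent vertices, and let $m$ be the other
neighbour of $p$. Then $m-p$ is perpendicular to $p'-p$, hence special. By (a)
and (b), $m_\xi-p$ is never special. So $m\notin\La$, and the same applies to
the fourth vertex. This proves $1_\La$.

\subsection{Closure}

Let $p\in P$, $m=m_\xi$ and $m'=m_{\xi'}$ be three vertices of a rectangle.
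They form a right triangle, which determines the rectangle. Write
$\zeta=\xi z$, $\om=\om_\xi$ and $\om'=\om_{\xi'}$. Up to exchanging $m$ and
$m'$, there are two cases.

\medskip\noindent
{\it The right angle is at $p$.} The angle between $\xi$ and $\xi'$ is a
multiple of $45^\circ$, so by (b) it is a right angle. Thus $\xi'=i\rho\xi$
with $\rho$ real and nonzero, and $\om'=-\om$. Using $|\om|=|p|$, we get
\[
0=(\zeta+\om-p)\cdot(i\rho\zeta-\om-p)=-\zeta\cdot w,\qquad
w=(\om+p)+i\rho(\om-p).
\]
For $p=\om,\,-\om,\,i\om,\,-i\om$ the vector $w$ equals, respectively,
\[
2\om,\qquad2i\rho\,\om,\qquad(1+\rho)(1+i)\om,\qquad(1-\rho)(1-i)\om .
\]
So $w$ is special or zero, and by (a) it is zero. Either $\rho=1$ and
$p=-i\om$, which gives the family of $\xi$, or $\rho=-1$ and $p=i\om=-i\om'$,
which gives the family of $\xi'$.

\medskip\noindent
{\it The right angle is at $m$.} We reduce the equation $(m-p)\cdot(m'-m)=0$
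modulo $L$. It follows that $L$ divides $(\om-p)\cdot(\om'-\om)$. This integer
has modulus at most $4$, so it is zero. There remain three possibilities.
\begin{itemize}
\item $\om'=\om$. Then $\xi'/\xi$ is real and $m'-m$ is parallel to $\zeta$.
By (b) it is not perpendicular to $m-p$.

\item $\om'\ne\om$ and $p=\om$. The equation reads
\[
|\zeta|^2\big(\Re(\xi'/\xi)-1\big)+\zeta\cdot(\om'-\om)=0 .
\]
The number $\Re(\xi'/\xi)$ is $0$ or $\pm2^k$ with $k\in\ZZ$. So the first term
is zero or has modulus at least $|\zeta|^2/2>2|\zeta|$. The second term has
modulus at most $2|\zeta|$, and it is nonzero by (a). This is impossible.

\item $p,\om,\om'$ are distinct. They lie on the unit circle and form a right
angle at $\om$, so $p=-\om'$ and $\om'=\pm i\om$. Then $\xi'=\rho(1\pm i)\xi$,
where $\rho$ is real and $|\rho|$ is an integer power of $2$. If $\rho\ne1$,
then $|\rho-1|\ge|\rho|/2$. So $(\xi'-\xi)z=(\rho-1\pm i\rho)\zeta$ makes an
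angle at most $\arctan2<64^\circ$ with the line $\RR\zeta$. By (b), the vectors
$m'-m$ and $m-p$ are then not perpendicular. Hence $\rho=1$. The upper sign
gives the family of $\xi$, and the lower sign that of $-i\xi$.
\end{itemize}
This proves $2_\La$.

\subsection{Few diagonals}

Fix $p\in P$ and a label $m\notin P$. The points to be counted lie on the line
$\ell$ through $m$ perpendicular to $m-p$. All $\xi\in\GG$ with the same value
$\om_\xi=\om$ are real multiples of one another. So $\La$ is contained in four
lines $\ell_\om=\om+\RR\,\xi z$, one for each $\om\in P$.

Suppose that $\ell=\ell_\om$. Then $m$ is the point of $\ell_\om$ closest to
$p$, so $0<|m-p|\le|\om-p|\le2$. Thus $m-p$ is special and perpendicular to
$\xi z$, contrary to (a). Hence $\ell$ meets each $\ell_\om$ at most once. This
proves $3_\La$. \qed

\section{The background: proof of Proposition \ref{prop:B}}\label{sec:periodic}

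\subsection{A periodic orbit with nonzero average}

For sequences with $B_{[\pm1]}=b_1$ and $B_{[\pm i]}=b_2$, the resonant system
is
\begin{equation}\label{eq:b}
-i\dot b_1=-|b_1|^2b_1+2b_2^2\ol{b_1},\qquad
-i\dot b_2=-|b_2|^2b_2+2b_1^2\ol{b_2}.
\end{equation}
We work on the invariant sphere $|b_1|^2+|b_2|^2=1$. The variables
\[
X+iY=2\ol{b_1}b_2,\qquad Z=|b_1|^2-|b_2|^2
\]
satisfy $X^2+Y^2+Z^2=1$ and determine $(b_1,b_2)$ up to a common phase. From
\eqref{eq:b},
\[
\dot X=YZ,\qquad\dot Y=3XZ,\qquad\dot Z=-4XY .
\]
So $h=2-3X^2+Y^2$ is conserved. For $h\in[\frac23,\frac34]$ take the solution
with $b_1(0),b_2(0)>0$ and $Z(0)=\sqrt{(1+h)/3}$. Substitution shows that
\[
X=\Big(\frac{2-h}3+\frac{1+h}{12}\sin^2\psi\Big)^{1/2},\qquad
Y=\frac{\sqrt{1+h}}2\sin\psi,\qquad Z=\sqrt{\frac{1+h}3}\cos\psi,
\]
where $\dot\psi=2\sqrt3X$ and $\psi(0)=0$. In particular $|Z|<1$, which gives
(i), and
\begin{equation}\label{eq:X}
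0.64<\sqrt{\frac{2-h}3}\le X\le\frac{\sqrt{3-h}}2<0.77 .
\end{equation}
Since $|b_1+b_2|^2=1+X$, we can write $b_1+b_2=\sqrt{1+X}\,e^{i\varphi}$ with
$\varphi(0)=0$. Adding the equations \eqref{eq:b}, multiplying by
$\ol{b_1}+\ol{b_2}$ and taking real parts, we find
\begin{equation}\label{eq:phase}
(1+X)\dot\varphi=-\frac{1+Z^2}2+X^2-Y^2+\frac X2=\frac{X-h}2 .
\end{equation}

Let $\Theta$ be the time at which $\psi=\pi$. By \eqref{eq:X}, $\Theta<2$. The
number $\varphi(\Theta)$ depends continuously on $h$. For $h=\frac23$,
\eqref{eq:X} gives $X\ge h$, so $\varphi(\Theta)\ge0$. For $h=\frac34$ it gives
$X\le h$, so $\varphi(\Theta)\le0$. We fix a value of $h$ for which
$\varphi(\Theta)=0$.

At time $\Theta$ the point $(X,Y,Z)$ has become $(X,-Y,-Z)$. Exchanging $b_1$
and $b_2$ has the same effect. Also, the nonzero number $b_1+b_2$ has returned
to its initial value. Hence $(b_1,b_2)(\Theta)=(b_2,b_1)(0)$, and by uniqueness
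\[
(b_1,b_2)(\tau+\Theta)=(b_2,b_1)(\tau)\qquad\text{for all }\tau .
\]
So the solution has period $2\Theta$, and $b_1$, $b_2$ have the same average
$g$, with $|g|\le1$. The initial values are real, so
$b_k(-\tau)=\ol{b_k(\tau)}$ and $g$ is real. By \eqref{eq:X} and
\eqref{eq:phase}, $|\dot\varphi|\le\frac1{25}$, hence $|\varphi|\le\frac2{25}$.
Thus $\Re(b_1+b_2)\ge1$ at all times and $g\ge\frac12$. This proves (ii).

\subsection{Stability of the orbit}

On $\CC^P$ the resonant system is Hamiltonian with four degrees of freedom.
Its Hamiltonian is
\[
-\tfrac12\sum_{p\in P}|\beta_p|^4
+4\Re\big(\beta_{[1]}\beta_{[-1]}\ol{\beta_{[i]}\beta_{[-i]}}\big).
\]
It is invariant under the three dimensional torus of rotations
$\beta_p\mapsto e^{i\vartheta_p}\beta_p$ with
$\vartheta_{[1]}+\vartheta_{[-1]}=\vartheta_{[i]}+\vartheta_{[-i]}$. The
Hamiltonian and the three quadratic generators of these rotations are first
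integrals in involution.

Let $\mathcal T$ be the union of all rotations of the orbit $B$. It is a
compact orbit of the four commuting flows. On $\mathcal T$ the three rotation
fields are independent, since no coordinate vanishes. The Hamiltonian field is
nowhere a linear combination of them. Otherwise $B$ would move by rotations and
$Z$ would be constant. So $\mathcal T$ is a compact regular component of a
common level set.

By the Liouville--Arnold theorem \cite[\S\S49--50]{Ar}, a neighbourhood of
$\mathcal T$ has smooth coordinates $(I,\chi)$, with $I$ in a ball of $\RR^4$
and $\chi\in\TT^4$, in which the system is $\dot I=0$, $\dot\chi=\varpi(I)$.
On a smaller ball the forced system reads
\[
\dot I=O(\|F\|),\qquad\dot\chi=\varpi(I)+O(\|F\|).
\]
If $d$ is small, the actions of $\beta$ stay within $O(d)$ of those of $B$. In
particular $\beta$ stays in the neighbourhood. The angles then differ by
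$O((1+\tau)d)$, which proves (iii). \qed

\section{The dyadic model: proof of Theorem \ref{thm:dyadic}}\label{sec:dyadic}

\subsection{Existence and conservation of energy}

The right side of \eqref{eq:dyadic} is a bounded quadratic map on the Hilbert
space defined by $E:=\sum4^jy_j^2<\infty$. So there is a local solution. It is
nonnegative because $y_j'\ge-2y_{j+1}y_j$. For weights $0\le w_j\le4^j$,
\begin{equation}\label{eq:weights}
\Big(\sum_jw_jy_j^2\Big)'=2\sum_j(w_{j+1}-2w_j)\,y_j^2y_{j+1}.
\end{equation}
Taking $w_j=2^j$ gives $\sum2^jy_j^2=1$, and so $y_j\le2^{-j/2}$. Taking
$w_j=4^j$ and using the Cauchy--Schwarz inequality gives
$E'\le4\sum2^{3j/2}y_j^2\le4E^{1/2}$. Hence the solution is global and
\begin{equation}\label{eq:E}
\sum_j4^jy_j(\sigma)^2\le4(1+\sigma)^2 .
\end{equation}

\subsection{Uniform decay}

Fix $k\ge0$ and put $w_j=(2/3)^{|j-k|}$. Consecutive weights have ratio
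$\frac32$ or $\frac23$, and $\sum w_j\le5$. Define
\[
N=\sum w_jy_j^2,\qquad J=\sum w_jy_jy_{j+1},
\]
\[
G=\sum w_jy_j^3,\qquad D=\sum w_jy_j^2y_{j+1},\qquad U=\sum w_jy_jy_{j+1}^2 .
\]
By \eqref{eq:weights}, $N'\le-D$. Next,
\[
(y_jy_{j+1})'=y_{j-1}^2y_{j+1}+y_j^3-2y_jy_{j+1}^2-2y_jy_{j+1}y_{j+2},
\]
and $2y_jy_{j+1}y_{j+2}\le y_j^2y_{j+1}+y_{j+1}y_{j+2}^2$. Summing, we get
$J'\ge G-D-\frac72U$. The Cauchy--Schwarz inequality gives
$U\le(\frac32DG)^{1/2}$, so $\frac72U\le\frac12G+10D$. Therefore
\[
J'\ge\tfrac12G-11D .
\]
The function $H=N-J/11$ thus satisfies $H'\le-G/22$. Since
$0\le J\le\sqrt{3/2}\,N$, we have $N/2\le H\le N$. By H\"older's inequality,
$G\ge N^{3/2}/\sqrt5$. Hence $H'\le-H^{3/2}/50$, that is,
$(H^{-1/2})'\ge1/100$. As $H(0)\le1$, we conclude that
\[
y_k\le(2H)^{1/2}\le\frac{\sqrt2}{1+\sigma/100}\le\frac{150}{1+\sigma}.
\]

\subsection{Location of the energy}

Put $c_1=1/(8\cdot150^2)$. By the decay just proved, the indices with
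$2^j<c_1(1+\sigma)^2$ contribute at most $\frac14$ to $\sum2^jy_j^2$. By
\eqref{eq:E}, so do the indices with $2^j>16(1+\sigma)^2$. The number of
remaining indices is bounded by an absolute constant, and they contribute at
least $\frac12$. One of them satisfies $2^jy_j^2\gtrsim1$. For this index,
$2^{j/2}\gtrsim1+\sigma$ and $y_j\gtrsim(1+\sigma)^{-1}$. \qed

\appendix

\section{Proof of Normal Form Theorem \ref{thm:NF}}\label{app:NF}

Conservation of mass and energy, with the embedding $H^1\subset L^4$, gives
$\|a(\tau)\|_1^2\le A^2+C\eps^2A^4$.

Let $\mathcal C(a,a',a'')_n=\sum_{n_1-n_2+n_3=n}\gamma_{n_1n_2n_3}\,
a_{n_1}\ol{a'_{n_2}}a''_{n_3}$, with any coefficients $|\gamma|\le1$. Then
\begin{equation}\label{eq:tri}
\|\mathcal C(a,a',a'')\|\lesssim\|a\|_{2/3}\|a'\|_{2/3}\|a''\|_{2/3},\qquad
\|\mathcal C(a,a',a'')\|_{2/3}\lesssim\|a\|_1\|a'\|_1\|a''\|_1 .
\end{equation}
Indeed, after taking absolute values of the coefficients these are estimates
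for a product of three functions. The first follows from
$H^{2/3}\subset L^6$. For the second we use
$\langle n\rangle^{2/3}\lesssim\sum_k\langle n_k\rangle^{2/3}$ and the
embeddings $H^{1/3}\subset L^3$ and $H^1\subset L^{12}$.

Both $R$ and $\NN$ have this form, so $\|\dot a\|_{2/3}\le C_A$ by
\eqref{eq:a}. Define
\[
\tilde a=a-\eps^2\Phi,\qquad
\Phi_n=\sum_{\substack{n_1-n_2+n_3=n\\ \Omega\ne0}}
\frac{e^{i\Omega\tau/\eps^2}}{\Omega}\,a_{n_1}\ol{a_{n_2}}a_{n_3}.
\]
Since $|\Omega|\ge1$, \eqref{eq:tri} gives $\|\Phi\|_{2/3}\le C_A$. Moreover
$-i\eps^2\dot\Phi=\NN-i\eps^2\Phi^*$, where $\Phi^*$ collects the three terms
in which the derivative falls on $a$. Thus
$-i\dot{\tilde a}=R(\tilde a)+f$ with
\[
f=R(a)-R(\tilde a)+i\eps^2\Phi^* .
\]
The first estimate in \eqref{eq:tri} gives $\|f\|\le C_A\eps^2$. \qed

\section{Proof of Approximation Theorem \ref{thm:approx}}\label{app:approx}

Since $\sum2^jy_j^2=1$, we have $\sum y_j\le\sqrt2$. Together with
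\eqref{eq:size} and \eqref{eq:dyadic} this gives
\begin{equation}\label{eq:Wbounds}
\|W\|_{\ell^1}\lesssim\eta,\qquad\|\dot W\|_{\ell^1}\lesssim\eta^2,\qquad
\|W\|_1\lesssim\eta L\le1 .
\end{equation}
In particular $\|a(0)\|_1\lesssim1$. Theorem \ref{thm:NF} and
$\eps^2\le\eta^3$ provide $\tilde a$ and $f$ with
\begin{equation}\label{eq:NFbounds}
\|\tilde a\|_{2/3}\lesssim1,\qquad\|\tilde a-a\|+\|f\|\lesssim\eta^3 .
\end{equation}
All constants below are independent of $L$, $\eta$ and $\eps$.

\subsection{Splitting the equation}

Write $\tilde a=\beta+v$, where $\beta$ is supported on $P$ and $v$ vanishes on
$P$. We sort the terms of $R(\beta+v)$ by their degree in $\beta$. By $1_\La$,
outside $P$ there is no term of degree three, and in the terms of degree two
the vertices in $P$ are adjacent. So, outside $P$,
\begin{equation}\label{eq:v}
-i\dot v=S_\beta v+Q(\beta;v)+R(v)+f .
\end{equation}
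Here $Q(\beta;v)=Q^+(\beta;v,v)+Q^-(\beta;v,v)$ and, for $n\notin P$,
\begin{align*}
(S_\beta v)_n&=2\sum_{(p,p',n_3)\in\AAA(n)}\beta_p\ol{\beta_{p'}}v_{n_3},\\
Q^+_n(\beta;v,v')&=\sum_{(n_1,p,n_3)\in\AAA(n)}v_{n_1}\ol{\beta_p}v'_{n_3},\\
Q^-_n(\beta;v,v')&=2\sum_{(p,n_2,n_3)\in\AAA(n)}\beta_p\ol{v_{n_2}}v'_{n_3},
\end{align*}
with $p,p'\in P$. We set these sequences equal to zero on $P$. The map $Q$ is
real linear in $\beta$, and it agrees with \eqref{eq:QW}.

\subsection{Removing the oscillation of the background}

The function $B-g\one_P$ is periodic with zero average, so it has a bounded
primitive $\widetilde B$. Define
\[
V=W+iQ(\widetilde B;W).
\]
By $2_\La$ the sequence $V$ is supported on $\La$. On $\La_j$ the correction is
$O(\eta^2(y_{j-1}+y_j))$, by \eqref{eq:QW}. Hence
\begin{equation}\label{eq:Vbounds}
\|V-W\|_{\ell^1}\lesssim\eta^2,\qquad\|V\|_{\ell^1}\lesssim\eta,\qquad
\|V\|_1\lesssim1 .
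\end{equation}
Recall that $-i\dot W=Q(g\one_P;W)$. Differentiating $V$ and using
\eqref{eq:Wbounds} and Young's inequality, we get
$-i\dot V=Q(B;W)+O(\eta^3)$ in $\ell^1$. Therefore
\begin{equation}\label{eq:residual}
\|Q(\beta;V)+i\dot V\|\lesssim\eta^3+\eta^2\|\beta-B\| .
\end{equation}

Let $r=v-V$. It vanishes on $P$. By \eqref{eq:hyp}, \eqref{eq:NFbounds} and
\eqref{eq:Vbounds}, $\|r(0)\|\lesssim\eta^2$ and $\|r(\tau)\|_{2/3}\lesssim1$.
Let $\tau_*$ be the largest time in $(0,\eta^{-1-\theta}]$ such that
\begin{equation}\label{eq:bootstrap}
\|r(\tau)\|\le\eta^{7/4}\qquad\text{on }[0,\tau_*].
\end{equation}
From now on $0\le\tau\le\tau_*$.

We need two bounds for the form
\[
\MM(w^1,w^2,w^3,w^4)=\sum|w^1_{n_1}w^2_{n_2}w^3_{n_3}w^4_{n_4}|,
\]
summed over $n_1+n_3=n_2+n_4$ with $|n_1|^2+|n_3|^2=|n_2|^2+|n_4|^2$. First, by
Young's inequality, $\MM$ is at most the product of the $\ell^1$ norms of any
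two entries and the $\ell^2$ norms of the other two. Second, Bourgain
\cite{Bo93} proved that
$\|e^{it\Delta}\phi\|_{L^4(\TT\times\TT^2)}\le C_\delta\|\phi\|_{H^\delta}$ for
every $\delta>0$. By H\"older's inequality this gives
$\MM\le C_\delta'\prod_k\|w^k\|_\delta$. We take $\delta=2/45$, so that
\[
\|r\|_\delta\le\|r\|^{14/15}\|r\|_{2/3}^{1/15}\lesssim\|r\|^{14/15}.
\]
If three entries of $\MM$ are equal to $r$ and the remaining one is $\beta$,
$V$, $r$ or $\one_P$, then \eqref{eq:bootstrap} gives
\begin{equation}\label{eq:cubic}
\MM\lesssim\|r\|^{14/5}\le\eta^3\|r\| .
\end{equation}

\subsection{The modes in $P$}

We have $-i\dot\beta=R(\beta)+F$. The forcing $F$ consists of $f$ and of the
rectangles with one or two vertices in $P$.

If a rectangle has exactly two vertices in $P$, its other vertices are outside
$\La$ by $1_\La$, and there $v=r$. These rectangles contribute $O(\|r\|^2)$.
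The rectangles with one vertex in $P$ contribute at most
\[
\MM(v,v,v,\one_P)\lesssim\eta^3+\eta^2\|r\|+\eta\|r\|^2+\eta^3\|r\| .
\]
So $\|F\|\lesssim\eta^3$. Proposition \ref{prop:B}(iii) applies with
$d\lesssim\eta^{2-\theta}$, and gives
\begin{equation}\label{eq:beta}
\|\beta-B\|\lesssim\eta^{1-2\theta}.
\end{equation}
Since $\max_\tau|b_k(\tau)|<1$, it follows that $\|\beta\|_{\ell^\infty}\le1$
for small $\eta$.

\subsection{The modes outside $P$}

By $1_\La$ we have $S_\beta V=0$. So \eqref{eq:v} becomes, outside $P$,
\[
-i\dot r=S_\beta r+\big(2Q^+(\beta;V,r)+Q^-(\beta;V,r)\big)
+Q^-(\beta;r,V)+Q(\beta;r)+R(V+r)+e,
\]
where $e=Q(\beta;V)+i\dot V+f$. We insert this in
$\frac12\frac d{d\tau}\|r\|^2=-\Im\langle-i\dot r,r\rangle$ and consider the
terms in turn.

\begin{itemize}
\item The number $\langle S_\beta r,r\rangle$ is real. Indeed, passing from the
rectangle $(p,p',n_3,n)$ to $(p',p,n,n_3)$ conjugates each summand.

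\item The numbers $\langle2Q^+(\beta;V,r),r\rangle$ and
$\langle Q^-(\beta;V,r),r\rangle$ are complex conjugates, as one sees by passing
from $(n_1,p,n_3,n)$ to $(p,n_1,n,n_3)$. Their sum is real.

\item The next term is
\[
\langle Q^-(\beta;r,V),r\rangle
=2\sum_{n\notin P}\ \sum_{(p,n_2,n_3)\in\AAA(n)}
\beta_pV_{n_3}\ol{r_{n_2}}\,\ol{r_n}.
\]
We use $|r_{n_2}r_n|\le\frac12(|r_{n_2}|^2+|r_n|^2)$ and the symmetry between
$n_2$ and $n$. By $3_\La$, for each $n$ there are at most $16$ pairs
$(p,n_3)\in P\times\La$, and each pair determines $n_2$. So this term has
modulus at most $32\|V\|_{\ell^\infty}\|r\|^2$. By Theorem \ref{thm:dyadic},
\eqref{eq:Vbounds} and $2g\ge1$,
\[
\|V\|_{\ell^\infty}\le\frac{150\,\eta}{1+\eta\tau}+O(\eta^2).
\]

\item By \eqref{eq:cubic} and the first bound for $\MM$,
\[
|\langle Q(\beta;r)+R(V+r),r\rangle|\lesssim\eta^3\|r\|+\eta^2\|r\|^2
\lesssim\eta^3\|r\| .
\]

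\item By \eqref{eq:NFbounds}, \eqref{eq:residual} and \eqref{eq:beta},
$\|e\|\lesssim\eta^{3-2\theta}$.
\end{itemize}

Altogether,
\[
\frac12\frac d{d\tau}\|r\|^2\le\frac{4800\,\eta}{1+\eta\tau}\,\|r\|^2
+C\eta^{3-2\theta}\|r\| .
\]
Gronwall's inequality and $\tau\le\eta^{-1-\theta}$ give
\[
\|r(\tau)\|\le(1+\eta\tau)^{4800}\big(\|r(0)\|+C\eta^{3-2\theta}\tau\big)
\lesssim\eta^{2-4803\,\theta}.
\]
We have $4803\,\theta<\frac14$. So for small $\eta_0$ the last bound implies
$\|r\|\le\frac12\eta^{7/4}$ on $[0,\tau_*]$. By continuity,
$\tau_*=\eta^{-1-\theta}$. Finally, outside $P$ we have
$a-W=r+(V-W)+(a-\tilde a)$, whose norm is at most
$\eta^{7/4}+O(\eta^2)\le2\eta^{7/4}$. \qed

\section{Notations}

\begin{itemize}
\item $\eps$: size of the datum. $\eta$: relative amplitude of $\La_0$.
$L$: frequency scale of $\La_0$.
\item $t$, $\tau=\eps^2t$, $\sigma=2g\eta\tau$: the times of \eqref{eq:NLS},
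\eqref{eq:a} and \eqref{eq:dyadic}.
\item $a$, $\tilde a$: rescaled Fourier coefficients before and after the
normal form. $R$: the resonant nonlinearity.
\item $P$: the unit square. $\La=\bigcup\La_j$: the generations. $[m]$: the
point with label $m$.
\item $B$: the periodic background, with average $g\one_P$.
\item $y$: the solution of the dyadic model. $W$: its lift \eqref{def:W}.
$V$: the corrected lift.
\item $\beta$, $v$: the parts of $\tilde a$ on and off $P$. $r=v-V$: the error.
\end{itemize}

\begin{thebibliography}{CKSTT10}

\bibitem[Arn89]{Ar} V.~I. Arnold, \emph{Mathematical Methods of Classical
Mechanics}, 2nd ed., Springer, 1989.

\bibitem[BFM11]{BFM} D.~Barbato, F.~Flandoli and F.~Morandin, Energy
dissipation and self-similar solutions for an unforced inviscid dyadic model,
\emph{Trans. Amer. Math. Soc.} 363 (2011).

\bibitem[Bou93]{Bo93} J.~Bourgain, Fourier transform restriction phenomena for
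certain lattice subsets and applications to nonlinear evolution equations.~I,
\emph{Geom. Funct. Anal.} 3 (1993), 107--156.

\bibitem[Bou96]{Bo96} J.~Bourgain, On the growth in time of higher Sobolev
norms of smooth solutions of Hamiltonian PDE, \emph{Int. Math. Res. Not.}
(1996), 277--304.

\bibitem[Bou00]{Bo00} J.~Bourgain, Problems in Hamiltonian PDE's, \emph{Geom.
Funct. Anal.}, Special Volume, Part I (2000), 32--56.

\bibitem[CF12]{CF} R.~Carles and E.~Faou, Energy cascades for NLS on the torus,
\emph{Discrete Contin. Dyn. Syst.} 32 (2012).

\bibitem[Che26a]{Ch1} X.~Chen, Infinite cascades for the defocusing cubic
nonlinear Schr\"odinger equation on the square torus, arXiv:2611.24906.

\bibitem[Che26b]{Ch2} X.~Chen, A note on the sharp growth of Sobolev norms for
the defocusing cubic NLS on the square torus, arXiv:2612.24938.

\bibitem[Chk08]{Che} A.~Cheskidov, Blow-up in finite time for the dyadic model
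of the Navier--Stokes equations, \emph{Trans. Amer. Math. Soc.} 360 (2008).

\bibitem[CKSTT10]{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and
T.~Tao, Transfer of energy to high frequencies in the cubic defocusing
nonlinear Schr\"odinger equation, \emph{Invent. Math.} 181 (2010), 39--113.

\bibitem[GG21]{GG} F.~Giuliani and M.~Guardia, Sobolev norms explosion for the
cubic NLS on irrational tori, arXiv:2110.15845.

\bibitem[GT12]{GT} B.~Gr\'ebert and L.~Thomann, Resonant dynamics for the
quintic nonlinear Schr\"odinger equation, \emph{Ann. Inst. H. Poincar\'e Anal.
Non Lin\'eaire} 29 (2012).

\bibitem[GV11]{GV} B.~Gr\'ebert and C.~Villegas-Blas, On the energy exchange
between resonant modes in nonlinear Schr\"odinger equations, \emph{Ann. Inst.
H. Poincar\'e Anal. Non Lin\'eaire} 28 (2011).

\bibitem[GHP15]{GHP} M.~Guardia, E.~Haus and M.~Procesi, Growth of Sobolev
norms for the analytic NLS on $\TT^2$, arXiv:1503.02468.

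\bibitem[GK15]{GK} M.~Guardia and V.~Kaloshin, Growth of Sobolev norms in the
cubic defocusing nonlinear Schr\"odinger equation, \emph{J. Eur. Math. Soc.} 17
(2015), 71--149; erratum, 19 (2017), 601--602.

\bibitem[Han14]{Ha14} Z.~Hani, Long-time instability and unbounded Sobolev
orbits for some periodic nonlinear Schr\"odinger equations, \emph{Arch. Ration.
Mech. Anal.} 211 (2014), 929--964.

\bibitem[HPTV15]{HPTV} Z.~Hani, B.~Pausader, N.~Tzvetkov and N.~Visciglia,
Modified scattering for the cubic Schr\"odinger equation on product spaces and
applications, \emph{Forum Math. Pi} 3 (2015), e4.

\bibitem[KP05]{KP} N.~H. Katz and N.~Pavlovi\'c, Finite time blow-up for a
dyadic model of the Euler equations, \emph{Trans. Amer. Math. Soc.} 357 (2005).

\bibitem[Kuk97]{Ku97} S.~B. Kuksin, Oscillations in space-periodic nonlinear
Schr\"odinger equations, \emph{Geom. Funct. Anal.} 7 (1997), 338--363.

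\bibitem[PTV17]{PTV} F.~Planchon, N.~Tzvetkov and N.~Visciglia, On the growth
of Sobolev norms for NLS on 2- and 3-dimensional manifolds, \emph{Anal. PDE} 10
(2017), 1123--1147.

\bibitem[Sta97]{St97} G.~Staffilani, Quadratic forms for a 2-D semilinear
Schr\"odinger equation, \emph{Duke Math. J.} 86 (1997).

\end{thebibliography}

\end{document}
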